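\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\lambda}
\newcommand{\lb}{{\bar\lambda}}
\newcommand{\jl}{\langle\lambda\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exe}[thm]{Example}

\begin{document}

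\title{Holomorphic discs and global solutions\\ of the Pavlov equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the integrable equation in dimension $2+1$ that Ovsienko and Roger obtained from the looped cotangent Virasoro algebra, also known as the Pavlov equation. We prove that its Cauchy problem has a unique global smooth solution for real smooth data of arbitrary size, both on the torus and for compactly supported data on the plane. On the torus, all the vector fields of the corresponding hierarchy are complete. The proof turns the equation of holomorphic discs into a scalar elliptic equation in $\bbR^4$.
\end{abstract}

\section{Introduction and motivations}

Ovsienko and Roger \cite{OR} constructed an analogue of the Virasoro algebra with two space variables and found a bi-Hamiltonian Euler equation on its dual. The first component of that system is a closed equation, which takes the place of KdV. It is integrable in the algebraic sense: it belongs to an infinite family of commuting vector fields.

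For the periodic KdV hierarchy much more is true, since all its vector fields have global flows. We ask whether this remains so in dimension $2+1$. Algebraic integrability does not decide the question. The Hopf equation $u_t=uu_x$ has infinitely many commuting symmetries, and all its non-constant periodic solutions break.

\subsection{The equation}

The equation of \cite{OR} is
$$
g_t=g_x\,\partial_x^{-1}g_y-g_y\,g+c\,\partial_x^{-1}g_{yy}.
$$
We take $g$ real and $c\in\bbR\setminus\{0\}$. Rescaling $g$ and $t$, we may assume $c=-1$. The local form of the equation is then
\begin{equation}\label{Sys}
g_t=h\,g_x-g\,h_x-h_y,\qquad h_x=g_y .
\end{equation}
With $g=v_x$ and $h=v_y$, this is the \emph{Pavlov equation}
\begin{equation}\label{Pav}
v_{xt}+v_{yy}+v_xv_{xy}-v_yv_{xx}=0 .
\end{equation}
It is a quasilinear wave equation for which the planes $t=\mathrm{const}$ are characteristic.

On the torus $\bbT^2=\bbR^2/\bbZ^2$ we use the normalization
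\begin{equation}\label{Norm}
\int_0^1 g\,dx=0,\qquad \int_0^1(h+g^2)\,dx=0,
\end{equation}
which fixes the meaning of $\partial_x^{-1}$. This is no restriction. For a doubly periodic solution of (\ref{Sys}), the first integral is a constant $\gamma$ and the second depends on $t$ only. Both are removed by evaluating $g-\gamma$ and $h+\kappa'(t)$ at $(x+\kappa(t),y+\gamma t,t)$ for a suitable function $\kappa$. Our phase space is thus
$$
\cP=\Big\{g\in C^\infty(\bbT^2,\bbR)\ \Big|\ \int_0^1g(x,y)\,dx=0\ \hbox{ for all } y\Big\}.
$$

\subsection{The hierarchy}

The Lax operator is the vector field
$$
L=\partial_y+(\la+g)\,\partial_x .
$$
For $g\in\cP$ there is a unique formal series $m=1+m_1\la^{-1}+m_2\la^{-2}+\cdots$ with coefficients in $C^\infty(\bbT^2)$ such that
\begin{equation}\label{Len}
Lm=g_x\,m,\qquad \int_0^1\frac{dx}{m}=1
\end{equation}
(see Section \ref{FormSec}). The first condition reads $\partial_xm_{k+1}=g_xm_k-g\,\partial_xm_k-\partial_ym_k$, which is the bi-Hamiltonian recursion of \cite{OR}. The hierarchy consists of the vector fields
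\begin{equation}\label{Hier}
g_{t_n}=-\partial_x m_{n+1},\qquad n\geq2,
\end{equation}
on $\cP$. One has $m_1=g$ and $m_2=-h$, so that $n=2$ gives (\ref{Sys}) and (\ref{Norm}).

\subsection{The main results}

\begin{thm}\label{TorThm}
For every $g_0\in\cP$ and every $n\geq2$, equation (\ref{Hier}) has a solution $g\in C^\infty(\bbT^2\times\bbR)$ with initial value $g_0$. Every smooth solution with this initial value, on any time interval, is a restriction of it. The flows commute, and those with $2\leq n\leq d$ define a smooth action of $\bbR^{d-1}$ on the Fr\'echet space $\cP$.
\end{thm}

In particular, the periodic Cauchy problem for (\ref{Sys}), (\ref{Norm}) is globally well posed for smooth data of any size.

\begin{thm}\label{PlThm}
Let $v_0\in C^\infty(\bbR^2,\bbR)$ be bounded together with all its derivatives and vanish for $|x|\geq D$; for instance, let $v_0$ have compact support. Then (\ref{Pav}) has a solution $v\in C^\infty(\bbR^2\times[0,\infty))$ such that
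$$
v(x,y,0)=v_0(x,y),\qquad v(x,y,t)=0\quad\hbox{for }x\geq D .
$$
For every $T>0$, it is the only smooth solution on $\bbR^2\times[0,T]$ with these properties.
\end{thm}

The condition for $x\geq D$ means that $\partial_x^{-1}=-\int_x^{\infty}$. This is the choice made by the inverse scattering transform, see \cite{GS}.

Let us describe the method. To each point of space-time we attach a map $\la\mapsto(X,Y)$ from the plane of the spectral parameter $\la=a+ib$ to the initial plane. It satisfies a Cauchy--Riemann equation that degenerates for real $\la$. The key observation is that this equation implies
$$
Y_{aa}+Y_{bb}+\frac2b\,Y_b=\partial_xg_0(X,Y)\,|\nabla Y|^2 .
$$
The left-hand side is the Laplacian of an axially symmetric function on $\bbR^4$, so the degeneracy disappears. A \emph{scalar} equation of this form has a maximum principle and an interior gradient estimate, however large $g_0$ is. Together with an averaging argument at $\la=\infty$, this gives a priori estimates for all data.

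Our estimates are uniform on bounded time intervals only, and we make no claim about $t\to\infty$. We also leave aside the second equation of the Euler system of \cite{OR}, which is linear once $g$ is known.

\subsection{Historical overview}

Equation (\ref{Pav}) goes back to Mikhalev \cite{Mik}. It was studied by Pavlov \cite{Pav} in the theory of hydrodynamic chains and by Dunajski \cite{Dun} in Einstein--Weyl geometry. The family (\ref{Hier}) is the universal hierarchy of Mart\'{\i}nez Alonso and Shabat \cite{MAS}.

Manakov and Santini \cite{MS} developed a formal inverse scattering transform on the plane, which predicts that there is no gradient catastrophe. Grinevich, Santini and Wu \cite{GSW} made it rigorous. They obtained global solutions, with bounds uniform in time, for compactly supported data satisfying a \emph{small norm} condition. For large data, Wu \cite{Wu} obtained solvability for a \emph{short time}. Theorem \ref{PlThm} gives existence without either restriction. We know of no earlier global existence theorem on the torus, even for small data. There the waves cannot disperse, and $L$ has no scattering data.

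The use of holomorphic discs comes from twistor theory. LeBrun and Mason \cite{LM} used such discs, without smallness assumptions, to classify the conformally compact globally hyperbolic Einstein--Weyl $3$-manifolds. Our discs are an intrinsic version of the solutions of the non-linear Riemann--Hilbert problem of \cite{MS,Wu}. The continuity method for such problems is well known, see \cite{For}. We also use the Bers--Vekua factorization of $\bar\partial-A$, and the classical fact that $\Im f/\Im\la$ is harmonic on $\bbR^4$ when $f$ is holomorphic and real on the real axis.

\section{Formal eigenfunctions and discs}

In this section we recall the formal solution of $L\psi=0$ and introduce the discs. The letter $g$ now denotes the initial potential, a smooth real function on $\bbR^2$.

\subsection{Reminder: the formal eigenfunction}\label{FormSec}

A \emph{formal eigenfunction} is a series $\psi=x-\la y+\sum_{k\geq1}\psi_k(x,y)\la^{-k}$ with smooth real coefficients such that $L\psi=0$. This means that
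\begin{equation}\label{Rec}
\partial_x\psi_1=-g,\qquad \partial_x\psi_{k+1}=-r_k,\qquad\hbox{where}\quad r_k=\partial_y\psi_k+g\,\partial_x\psi_k .
\end{equation}
The truncation $\Psi_N=x-\la y+\sum_{k\leq N}\psi_k\la^{-k}$ satisfies
\begin{equation}\label{Trunc}
L\Psi_N=\la^{-N}r_N .
\end{equation}
We call $g$ \emph{admissible} if it is equipped with a formal eigenfunction such that, for every $k$,
\begin{equation}\label{Bd}
|\psi_k|\leq C_k(1+|y|),\ \hbox{ and each derivative of $\psi_k$ of positive order is bounded.}
\end{equation}

\begin{lem}\label{FormLem}
(i) Every $g\in\cP$ is admissible, with $\psi_k(x+1,y)=\psi_k(x,y)$ and $\psi_k(x,y+1)=\psi_k(x,y)+c_k$ for some constants $c_k$.

(ii) If a series $\sum_{k\geq1}f_k\la^{-k}$ with $x$-periodic coefficients is annihilated by $L$, then its coefficients are constant.
\end{lem}

\begin{proof}
(i) Suppose that the prescribed value of $\partial_x\psi_k$ belongs to $\cP$. Take its primitive in $x$ with zero mean, and add a function $e_k(y)$ with $e_k'=-\int_0^1g\,\partial_x\psi_k\,dx$. The result $\psi_k$ has the required properties, and $r_k\in\cP$.

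(ii) The first non-zero coefficient satisfies $\partial_xf_k=0$ and $\partial_xf_{k+1}+\partial_yf_k=0$. Integration in $x$ shows that $f_k$ is constant. Subtract $f_k\la^{-k}$ and repeat.
\end{proof}

Since $L\psi_x=-g_x\psi_x$, the series $m=1/\psi_x$ satisfies (\ref{Len}). It is the only solution, because (\ref{Len}) determines recursively both $\partial_xm_k$ and $\int_0^1m_k\,dx$.

Let $Q_n=(\la^nm)_+$ be the polynomial part of $\la^nm$. The polynomial $(L-g_x)Q_n$ equals $-(L-g_x)(m_{n+1}\la^{-1}+\cdots)$, whence
\begin{equation}\label{ZC}
LQ_n-g_xQ_n=-\partial_xm_{n+1}.
\end{equation}
Thus (\ref{Hier}) is equivalent to $[L,\,\partial_{t_n}+Q_n\partial_x]=0$.

\subsection{Symmetric functions}

Write $\la=a+ib$ and $\jl=1+|\la|$. A function $f$ of $\la$ is \emph{symmetric} if $f(\lb)=\overline{f(\la)}$. For a real function this means that it is even in $b$. A smooth symmetric function is written uniquely as $f=f^0-\la f^1$ with smooth real even \emph{components}
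$$
f^1=-b^{-1}\Im f,\qquad f^0=\Re f+af^1 .
$$

We regard even functions as functions on $\bbR^4=\bbR\times\bbR^3$, where $|b|$ is the distance to the first axis. This identification preserves the classes $C^\infty$ and $C^{k,\alpha}$, $k\leq2$. The Laplacian of $\bbR^4$ becomes $\Delta=\partial_a^2+\partial_b^2+2b^{-1}\partial_b$, and for symmetric $f$
\begin{equation}\label{Lap}
\Delta\left(b^{-1}\Im f\right)=4\,b^{-1}\Im f_{\la\lb}.
\end{equation}

\subsection{The disc equation}

\begin{defi}
A \emph{disc} is a smooth map $U=(X,Y):\bbC\to\bbR^2$, even in $b$, such that
\begin{equation}\label{Disc}
X_\lb=\big(\la+g(X,Y)\big)\,Y_\lb .
\end{equation}
\end{defi}

Over the upper half-plane, the graph of $U$ is a holomorphic curve for the complex structure whose $(0,1)$-vectors are $L$ and $\partial_\lb$. This explains the name.

Functions of $(x,y,\la)$ will be evaluated along a disc at $(U(\la),\la)$, often without mention. The chain rule gives
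\begin{equation}\label{Chain}
\partial_\lb\big(f(U,\la)\big)=(Lf)\,Y_\lb+f_\lb .
\end{equation}

\begin{prop}\label{EllProp}
An even solution of (\ref{Disc}) of class $C^{2,\alpha}$ satisfies $|\nabla X|=|\la+g|\,|\nabla Y|$ and
\begin{equation}\label{Ell}
\Delta Y=g_x\,|\nabla Y|^2,\qquad
\Delta X=4Y_a+\big(g_y+2(a+g)g_x\big)|\nabla Y|^2 .
\end{equation}
In particular it is smooth, and the maximum of $|Y|$ on $\{|\la|\leq R\}$ is attained for $|\la|=R$.
\end{prop}

\begin{proof}
The first identity is the modulus of (\ref{Disc}). In real form, (\ref{Disc}) reads
$$
X_a=(a+g)Y_a-bY_b,\qquad X_b=(a+g)Y_b+bY_a .
$$
The equality $X_{ab}=X_{ba}$ gives $b\,\Delta Y=g_x(X_bY_a-X_aY_b)=b\,g_x|\nabla Y|^2$. Similarly,
$$
\Delta X=(a+g)\Delta Y+4Y_a+g_x\nabla X\cdot\nabla Y+g_y|\nabla Y|^2,
$$
and $\nabla X\cdot\nabla Y=(a+g)|\nabla Y|^2$. Smoothness follows by elliptic regularity in $\bbR^4$. The maximum principle applies because $Y$ is annihilated by the linear operator $\Delta-g_x\nabla Y\cdot\nabla$.
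\end{proof}

Fix an integer $d\geq2$, and let $\bbR_d[\la]$ be the space of real polynomials of degree at most $d$.

\begin{defi}
A disc $U$ has \emph{label} $P\in\bbR_d[\la]$ if the function
$$
G(\la)=\Psi_d(U(\la),\la)-P(\la)
$$
satisfies $G\to0$ and $b^{-1}\Im G\to0$ as $\la\to\infty$.
\end{defi}

The second component of $\Psi_d(U,\la)$ is
\begin{equation}\label{Yd}
\widetilde Y=Y+\sum_{k=1}^d\beta_k(\la)\,\psi_k(U),\qquad \beta_k=-b^{-1}\Im\la^{-k}.
\end{equation}
Here $\beta_k$ is smooth for $\la\neq0$ and homogeneous of degree $-k-1$. Under (\ref{Bd}), therefore,
\begin{equation}\label{YYd}
|\widetilde Y-Y|\leq C|\la|^{-2}(1+|Y|)\qquad\hbox{for }|\la|\geq1 .
\end{equation}
For a disc with label $P$ one has $\widetilde Y-P^1\to0$.

\begin{exe}\label{FlatEx}
The constant disc $(x,y)$ has label $x-\la y$. If $g$ and all $\psi_k$ vanish, then
$$
X=x+t|\la|^2,\qquad Y=y+2ta
$$
is a disc with label $x-\la y-\la^2t$. For $t>0$ its image is the region $4t(X-x)\geq(Y-y)^2$. This is the domain of dependence of $(x,y,t)$ for the equation $v_{xt}+v_{yy}=0$.
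\end{exe}

\section{A priori estimates}

In this section we bound a disc in terms of its label. We assume (\ref{Bd}) only for $k\leq d$, and the constants depend on the potential only through these bounds.

We use the interior gradient estimate of Ladyzhenskaya and Ural'tseva \cite[Ch.~4, \S\S1--3]{LU} in the following form. \emph{If a real function $u$ of class $C^2$ on a ball of radius $1/2$ in $\bbR^4$ satisfies}
\begin{equation}\label{LUeq}
|u|\leq M,\qquad |\Delta u|\leq M(1+|\nabla u|^2),
\end{equation}
\emph{then $|\nabla u|$ at the centre is bounded by a constant depending only on $M$.} The number $M$ need not be small.

\subsection{Averaging at infinity}

Applied directly to (\ref{Ell}), this estimate is too weak for large $\la$, since $Y$ grows. We apply it to $\widetilde Y$ instead.

\begin{lem}\label{GradLem}
For every $M$ there are $\rho_0$ and $C$ with the following property. If $\rho\geq\rho_0$ and a disc satisfies $|Y|\leq M\rho^{d-1}$ for $|\la|\leq2\rho$, then $|\nabla Y|\leq C\rho^{d-2}$ for $|\la|=\rho$.
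\end{lem}

\begin{proof}
Put $q=\la^{-d}$ and $r=r_d$. By (\ref{Trunc}) and (\ref{Chain}),
\begin{equation}\label{dbarG}
\partial_\lb\big(\Psi_d(U,\la)\big)=q\,r\,Y_\lb .
\end{equation}
Apply (\ref{Lap}), and use $X_\la=(\lb+g)Y_\la$ and $4Y_{\la\lb}=g_x|\nabla Y|^2-2Y_b/b$. This gives
\begin{align*}
-\Delta\widetilde Y={}&\frac{\Im\big[q\,(r_y+(\lb+g)r_x+g_xr)\big]}{b}\,|\nabla Y|^2\\
&+2r\,\frac{\Im q'}{b}\,Y_a+\frac{2r}b\Big(\Re q'-\frac{\Im q}{b}\Big)Y_b .
\end{align*}
The smooth function $\Re q'-b^{-1}\Im q$ vanishes for $b=0$, so no coefficient is singular on the real axis. By homogeneity,
$$
|\Delta\widetilde Y|\leq C\big(\rho^{-d}|\nabla Y|^2+\rho^{-d-2}|\nabla Y|\big)
\qquad\hbox{for }\rho/2\leq|\la|\leq2\rho .
$$
On the same set $|\nabla X|\leq C\rho|\nabla Y|$, and (\ref{Yd}) gives $|\nabla\widetilde Y-\nabla Y|\leq C\rho^{-1}|\nabla Y|+C\rho^{d-4}$. For large $\rho$ it follows that
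$$
|\nabla Y|\leq2|\nabla\widetilde Y|+C\rho^{d-4}.
$$
The function $u(\mu)=\rho^{1-d}\,\widetilde Y(\rho\mu)$ therefore satisfies $|u|\leq C$ and $|\Delta u|\leq C\rho^{-1}(1+|\nabla u|^2)$ for $1/2\leq|\mu|\leq2$. By the gradient estimate, $|\nabla u|\leq C$ for $|\mu|=1$.
\end{proof}

\subsection{The label controls the disc}

We denote the Cauchy transform by
$$
\cC F(\la)=\frac1\pi\int_\bbC\frac{F(\mu)}{\la-\mu}\,d^2\mu,\qquad \partial_\lb\,\cC F=F .
$$

\begin{prop}\label{AprProp}
Let $P$ range over a bounded subset of $\bbR_d[\la]$. Then, uniformly over all discs with label $P$, the map $U$ and each of its derivatives are bounded by polynomials in $|\la|$. Moreover,
\begin{equation}\label{Gest}
|G|\leq C,\qquad |G_\lb|\leq C|\la|^{-2}\qquad\hbox{for }|\la|\geq2 .
\end{equation}
\end{prop}

\begin{proof}
Choose $K\geq1$ such that $|P^1|\leq K|\la|^{d-1}$ and $|\nabla P^1|\leq K|\la|^{d-2}$ for $|\la|\geq1$ and all $P$ under consideration. By (\ref{YYd}) and the definition of the label, each disc has a least $R\geq1$ such that $|Y|\leq2K|\la|^{d-1}$ for $|\la|\geq R$. The maximum principle gives
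\begin{equation}\label{MaxY}
|Y|\leq2K\max(R,|\la|)^{d-1}\qquad\hbox{on }\bbC .
\end{equation}
The main point is to bound $R$. We assume that $R$ is large and estimate $\Im G=-b(\widetilde Y-P^1)$ on the circle $|\la|=R$ in two ways.

\emph{Lower bound.} By the minimality of $R$, there is a point of this circle where $|Y|=2KR^{d-1}$, and so $|Y-P^1|\geq KR^{d-1}$. By (\ref{MaxY}) and Lemma \ref{GradLem}, one has $|\nabla(Y-P^1)|\leq CR^{d-2}$ on the circle. Hence $|Y-P^1|\geq\frac12R^{d-1}$ on an arc whose angle is bounded below. At some point of this arc, $|b|/R$ is also bounded below. Using (\ref{YYd}), we obtain
\begin{equation}\label{Low}
\max_{|\la|=R}|\Im G|\geq c_0R^d,
\end{equation}
where $c_0>0$ does not depend on the disc.

\emph{Upper bound.} Fix $\eps\in(0,1)$ and let $\Omega=\{|\la|\geq\eps R\}$. If $R$ exceeds a number depending on $\eps$, then Lemma \ref{GradLem}, with $M=2K(2/\eps)^{d-1}$, gives $|\nabla Y|\leq C_\eps|\la|^{d-2}$ on $\Omega$. By (\ref{dbarG}), $|G_\lb|\leq C_\eps|\la|^{-2}$ there. Consequently $G_0=\cC(\mathbf 1_\Omega\,G_\lb)$ is continuous, tends to $0$ at infinity, and satisfies $|G_0|\leq C_\eps$.

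The function $G-G_0$ is holomorphic inside $\Omega$ and tends to $0$ at infinity. On $\partial\Omega$ we have $|b|\leq\eps R$, so (\ref{MaxY}) and (\ref{YYd}) give $|\Im G|\leq C\eps R^d$ with $C$ independent of $\eps$. The maximum principle for the harmonic function $\Im(G-G_0)$ yields
$$
|\Im G|\leq C\eps R^d+2C_\eps\qquad\hbox{on }\Omega .
$$
Choose $\eps$ with $C\eps\leq c_0/2$. Comparison with (\ref{Low}) now bounds $R$.

\emph{The remaining estimates.} We have proved that $|Y|\leq C\jl^{d-1}$. Lemma \ref{GradLem} for large $\la$, and the gradient estimate applied to (\ref{Ell}) for bounded $\la$, give $|\nabla Y|\leq C\jl^{d-2}$. Hence $|G_\lb|\leq C|\la|^{-2}$ for $|\la|\geq1$.

Repeat the above decomposition with $\Omega=\{|\la|\geq1\}$. The holomorphic function $G-G_0$ vanishes at infinity and has uniformly bounded imaginary part, so it is uniformly bounded for $|\la|\geq2$. This proves (\ref{Gest}). From the definition of $G$ we get $|X|\leq C\jl^d$ for $|\la|\geq2$. The same bound holds everywhere because $|\nabla X|=|\la+g|\,|\nabla Y|$.

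The right-hand sides of (\ref{Ell}) are now polynomially bounded. Interior elliptic estimates on unit balls of $\bbR^4$ give polynomial bounds for $U$ in $C^{1,\alpha}$, and then successively in every $C^{k,\alpha}$.
\end{proof}

\section{The space of discs}

In this section $g$ is admissible. We classify the labelled discs and derive the Lax equations from them.

\begin{thm}\label{DiscThm}
Every $P\in\bbR_d[\la]$ is the label of exactly one disc. This disc depends smoothly on $P$.
\end{thm}

\subsection{Reduction to a $\bar\partial$-equation}

Let $\chi$ be a smooth function on $\bbR$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Form the Borel sum
$$
\Psi(x,y,\la)=x-\la y+\sum_{k\geq1}\chi(|\la|/R_k)\,\psi_k(x,y)\,\la^{-k}.
$$
If the numbers $R_k$ are large and increase fast enough, it has the following properties.

\begin{itemize}
\item[(a)] For every $N$, the function $\Psi-\Psi_N$ and each of its derivatives are $O((1+|y|)|\la|^{-N-1})$ for $|\la|\geq1$. Hence $L\Psi$, $\Psi_\lb$ and each of their derivatives are $O((1+|y|)\jl^{-N})$ for every $N$.
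\item[(b)] One has $|\Psi_x-1|\leq\frac12$ and $|\Psi^1-y|\leq\frac12(1+|y|)$. The differential of $\Phi_\la:(x,y)\mapsto(\Psi^0,\Psi^1)$ is within $\frac12$ of the identity.
\end{itemize}

Thus $\Phi_\la$ is a diffeomorphism of $\bbR^2$. Every derivative of positive order of $\Phi_\la^{-1}(x',y')$, with respect to $(x',y',a,b)$, is bounded by a polynomial in $|y'|$.

Fix $\alpha\in(0,1)$. Let $C^{k,\alpha}_j$ be the space of functions on $\bbC$ whose $C^{k,\alpha}$-norm on the unit ball centred at $\la$ is $O(\jl^{-j})$. Define the real Banach spaces
\begin{align*}
\cA_j&=\{f\hbox{ symmetric}\mid \Re f,\ b^{-1}\Im f\in C^{2,\alpha}_j\},\\
\cB_j&=\{F\hbox{ symmetric}\mid F\in C^{1,\alpha}_j,\ \ b^{-1}\Im F_\la\in C^{0,\alpha}_j\}.
\end{align*}
They are chosen so that no derivative is lost in passing to components. The next lemma and Lemma \ref{SmLem} are proved in the Appendix.

\begin{lem}\label{SpLem}
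(i) Multiplication $\cA_j\times\cB_k\to\cB_{j+k-1}$ and $\partial_\lb:\cA_j\to\cB_{j-1}$ are bounded.

(ii) The map $\cC:\cB_3\to\cA_1$ is bounded, and $|b^{-1}\Im\cC F|\leq C\jl^{-2}\|F\|_{\cB_3}$.
\end{lem}

Given $(P,F)\in\bbR_d[\la]\times\cB_3$, put
$$
W=P+\cC F,\qquad U=(X,Y)=\Phi_\la^{-1}(W^0,W^1).
$$
Then $\Psi(U,\la)=W$ and $Y=O(\jl^{d-1})$. Define
\begin{equation}\label{Ndef}
\cN(P,F)=(L\Psi)(U,\la)\,Y_\lb+\Psi_\lb(U,\la).
\end{equation}

\begin{lem}\label{SmLem}
For every $j$, the map $\cN:\bbR_d[\la]\times\cB_3\to\cB_j$ is smooth.
\end{lem}

Differentiating $\Psi(U,\la)=W$ with respect to $\lb$, one finds
\begin{equation}\label{FN}
F-\cN(P,F)=\Psi_x\cdot\big(X_\lb-(\la+g)Y_\lb\big).
\end{equation}

\begin{prop}\label{ZProp}
The discs with label $P$ correspond bijectively to the solutions of $F=\cN(P,F)$. The set $\cZ$ of all solutions $(P,F)$ is proper over $\bbR_d[\la]$.
\end{prop}

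\begin{proof}
If $F=\cN(P,F)$, then $U$ is a disc by (\ref{FN}) and Proposition \ref{EllProp}. Its label is $P$, by (a) and Lemma \ref{SpLem}(ii).

Conversely, let $U$ be a disc with label $P$. Put $W=\Psi(U,\la)$ and $F=W_\lb$. By (\ref{Chain}), (a) and Proposition \ref{AprProp}, $F$ is a Schwartz function. The function $W-P-\cC F$ is entire and tends to $0$, so it vanishes. Thus $U$ comes from $(P,F)$, and $F=\cN(P,F)$ by (\ref{FN}).

When $P$ stays bounded, the same estimates show that $F$ stays in a bounded subset of the Schwartz space. Such a set is precompact in $\cB_3$, and $\cZ$ is closed.
\end{proof}

\subsection{The linearized equation}

Let $U$ be a labelled disc and let $(\xi,\eta)$ be a variation of $U$. Its normal part is $w=\xi-(\la+g)\eta$. By (\ref{Chain}), $w_\lb=\xi_\lb-(\la+g)\eta_\lb-\eta\,(Lg)Y_\lb$. Therefore the variation of $X_\lb-(\la+g)Y_\lb$ is
\begin{equation}\label{Lin}
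\xi_\lb-(\la+g)\eta_\lb-(g_x\xi+g_y\eta)Y_\lb=w_\lb-g_xY_\lb\,w .
\end{equation}
Since $L\Psi_x=(L\Psi)_x-g_x\Psi_x$, every function $f$ of class $C^1$ satisfies
\begin{equation}\label{Gauge}
\Psi_x\big(f_\lb-g_xY_\lb f\big)=(\partial_\lb-A)(\Psi_xf),
\qquad A=\frac{(L\Psi)_xY_\lb+\Psi_{x\lb}}{\Psi_x}.
\end{equation}
The coefficient $A$ is a symmetric Schwartz function. Put $\varphi=\cC A$. Then $\varphi$ is symmetric, $e^{\pm\varphi}-1\in\cA_1$, and
\begin{equation}\label{Sim}
\partial_\lb-A=e^{\varphi}\circ\partial_\lb\circ e^{-\varphi}.
\end{equation}

\begin{prop}\label{InvProp}
At every point of $\cZ$, the differential of $F\mapsto F-\cN(P,F)$ is an automorphism of $\cB_3$.
\end{prop}

\begin{proof}
Let $\cX=\cC\cB_3\subset\cA_1$. By Liouville's theorem, $\cX$ consists of the symmetric $C^1$-functions $f$ that tend to $0$ at infinity and have $f_\lb\in\cB_3$. In particular $\cA_4\subset\cX$.

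A variation $\dot F$ produces variations $\dot W=\cC\dot F$ and $(\xi,\eta)$, related by $\dot W=\Psi_x\xi+\Psi_y\eta$. Put
\begin{equation}\label{Om}
\omega=\Psi_xw=\dot W-(L\Psi)\,\eta .
\end{equation}
By (\ref{FN}), (\ref{Lin}) and (\ref{Gauge}), the differential is the composition
$$
\dot F\longmapsto\dot W\longmapsto\omega\longmapsto(\partial_\lb-A)\,\omega .
$$

The first arrow is a bijection from $\cB_3$ to $\cX$.

For the second, $\eta$ belongs to some $\cA_{-j}$ and $(L\Psi)(U,\la)$ is a Schwartz function. Hence $(L\Psi)\eta\in\cA_4$ and $\omega\in\cX$. Conversely, any $\omega\in\cX$ determines
$$
\eta=-b^{-1}\Im(\omega/\Psi_x),\qquad \xi=\Re(\omega/\Psi_x)+(a+g)\eta .
$$
Again $\eta$ belongs to some $\cA_{-j}$, so $\dot W=\omega+(L\Psi)\eta\in\cX$. The second arrow is thus a bijection of $\cX$.

By Lemma \ref{SpLem}(i), multiplication by $e^{\pm\varphi}$ preserves $\cB_3$. It also preserves $\cX$, since $(e^{\pm\varphi}f)_\lb=e^{\pm\varphi}(f_\lb\pm Af)$. By (\ref{Sim}), the third arrow is a bijection from $\cX$ to $\cB_3$.
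\end{proof}

\begin{proof}[Proof of Theorem \ref{DiscThm}]
By Proposition \ref{InvProp} and the implicit function theorem, the projection $\cZ\to\bbR_d[\la]$ is a local diffeomorphism. It is proper, so all its fibres have the same finite cardinality.

Consider a disc with label $0$. By (\ref{YYd}), $Y\to0$ at infinity, so $Y=0$ by the maximum principle. Then $X$ is constant, and the label forces $X=0$. This constant disc does have label $0$. Hence every fibre consists of one point.
\end{proof}

\subsection{The Lax equations}

Let $F(P)$ be the solution just obtained. Since $F=\cN(P,F)$, it is a smooth function of $P$ with values in every $\cB_j$. Therefore $W$ has the asymptotic expansion
$$
\widehat W=P+\sum_{k\geq1}u_k(P)\,\la^{-k},\qquad
u_k=\frac1\pi\int_\bbC\mu^{k-1}F(\mu)\,d^2\mu,
$$
as $\la\to\infty$. The coefficients $u_k$ are real and smooth, and the expansion may be differentiated with respect to $P$. We use the coordinates
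$$
P=x-\la t_1-\la^2t_2-\cdots-\la^dt_d,\qquad t_1=y .
$$

\begin{prop}\label{LaxProp}
Put $m=1/\widehat W_x$ and $Q_n=(\la^nm)_+$. Then, for $1\leq n\leq d$,
\begin{equation}\label{Lax}
\partial_{t_n}\widehat W+Q_n\widehat W_x=0,\qquad \partial_{t_n}u_1=m_{n+1}.
\end{equation}
For $t_2=\dots=t_d=0$ one has $\widehat W=\psi$.
\end{prop}

\begin{proof}
Differentiate the family of discs in a direction $\dot P$, and define $\omega$ by (\ref{Om}). It has the same asymptotic expansion as $\dot W$. By (\ref{Lin})--(\ref{Sim}), the function $e^{-\varphi}\omega$ is entire. It has polynomial growth, so it is a polynomial.

For $\dot P=1$ this polynomial is $1$, so $e^\varphi$ has the expansion $\widehat W_x$. For general $\dot P$, comparison of the expansions gives
\begin{equation}\label{OmP}
\omega=(\dot P\,m)_+\,e^{\varphi}.
\end{equation}
The choice $\dot P=-\la^n$ gives the first equation in (\ref{Lax}). The second is its coefficient of $\la^{-1}$, because $Q_n\widehat W_x=\la^n-m_{n+1}\la^{-1}+\cdots$. The last statement holds because the disc with label $x-\la y$ is constant.
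\end{proof}

Put $v=-u_1$ and $t=t_2$. Then $m_1=v_x$ and $m_2=-v_y$, so that
\begin{equation}\label{Q12}
Q_1=\la+v_x,\qquad Q_2=\la^2+\la v_x-v_y .
\end{equation}
The commutator of $\partial_t+Q_2\partial_x$ and $\partial_y+Q_1\partial_x$ is $(v_{xt}+v_{yy}+v_xv_{xy}-v_yv_{xx})\,\partial_x$, and it annihilates $\widehat W$. Thus $v$ is a global smooth solution of (\ref{Pav}), with $v_x=g$ initially.

\begin{rmk}
This holds for every admissible potential. By the proof of Lemma \ref{FormLem}(i), it is enough that $g$ be bounded with all its derivatives and periodic in $x$ with zero mean. Neither periodicity nor decay in $y$ is needed.
\end{rmk}

\section{The Cauchy problem on the torus}

In this section we prove Theorem \ref{TorThm}.

\subsection{Existence and dependence on the data}\label{DepSec}

Let $g_0\in\cP$, and take the formal eigenfunction of Lemma \ref{FormLem}. If $U$ has label $P$, then $U+(1,0)$ and $U+(0,1)$ are discs with labels $P+1$ and $P-\la$. By the uniqueness in Theorem \ref{DiscThm} and property (a),
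$$
u_k(P+1)=u_k(P),\qquad u_k(P-\la)=u_k(P)+c_k .
$$
Hence, for fixed $(t_2,\dots,t_d)$, the function $g=-\partial_xu_1$ belongs to $\cP$. By (\ref{Lax}) with $n=1$, the series $\widehat W+\sum_{n\geq2}\la^nt_n$ is a formal eigenfunction of $g$ as in Lemma \ref{FormLem}(i). So $m=1/\widehat W_x$ is the series (\ref{Len}) of $g$. The second equation in (\ref{Lax}) now shows that $g$ solves all the equations (\ref{Hier}) with $n\leq d$ simultaneously, on $\bbT^2\times\bbR^{d-1}$.

Suppose that $g_0$ depends smoothly on a parameter $s$ in a compact interval. The coefficients $\psi_k$ can be chosen smooth in $s$. The numbers $R_k$ can be chosen independent of $s$, and so that (a) also holds for the derivatives in $s$. Then $\cN$ is smooth in $(s,P,F)$. By the implicit function theorem, $F$ and $u_k$ are smooth in $(s,P)$.

The solution map $\bbR^{d-1}\times\cP\to\cP$ therefore takes smooth curves to smooth curves. For Fr\'echet spaces this implies that it is smooth, and in particular continuous \cite{KM}.

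\subsection{Uniqueness}

Let $g(s)$, for $s$ between $0$ and $T$, be any smooth solution of the $n$-th equation (\ref{Hier}), where $n\leq d$. Choose formal eigenfunctions $\psi(s)$ as in Lemma \ref{FormLem}(i), smoothly in $s$.

The series $\partial_s\psi+Q_n\psi_x-\la^n$ contains only negative powers of $\la$, has $x$-periodic coefficients, and is annihilated by $L$. By Lemma \ref{FormLem}(ii), its coefficients depend on $s$ only. Subtracting its integral over $[0,s]$ from $\psi(s)$, we may assume that
\begin{equation}\label{PsiEv}
\partial_s\psi+Q_n\psi_x=\la^n .
\end{equation}

Fix $(x,y)$. Let $U_s$ be the disc for the potential $g(s)$ with label
$$
P_s=x-\la y-(T-s)\la^n,
$$
and let $u_k(s)$ be the coefficients of its expansion. By Section \ref{DepSec} they are smooth in $s$. We claim that they are constant.

Let $(\xi,\eta)=\partial_sU_s$ and $w=\xi-(\la+g)\eta$. Differentiating (\ref{Disc}) and using (\ref{Lin}), we get
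$$
w_\lb-g_xY_\lb\,w=(\partial_sg)\,Y_\lb .
$$
By (\ref{Chain}), (\ref{ZC}) and (\ref{Hier}), the function $Q_n(U_s,\la)$ satisfies the same equation. Hence $\omega=\Psi_x(w-Q_n)$ is annihilated by $\partial_\lb-A$.

On the other hand, $\partial_sW=\Psi_xw+(L\Psi)\eta+\partial_s\Psi$. By (a) and (\ref{PsiEv}), $\omega$ has the same asymptotic expansion as $\partial_sW-\la^n$, namely $\sum_ku_k'(s)\la^{-k}$. So the entire function $e^{-\varphi}\omega$ tends to $0$ and vanishes identically. This proves the claim.

The disc $U_T$ is constant, so $u_1(T)$ is the value of $\psi_1(T)$ at $(x,y)$. The number $u_1(0)$ is the one constructed from $g(0)$ in Section \ref{DepSec}. Thus $g(T)$ coincides with the constructed solution.

Uniqueness gives the group law for each flow. Together with the existence of simultaneous solutions, it shows that the flows commute. Theorem \ref{TorThm} is proved.

\begin{rmk}
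For real $\la$, the flow of $\partial_{t_n}+Q_n\partial_x$ is a curve in the loop group of $\mathrm{Diff}(S^1)$, now defined for all times, which conjugates $L(0)$ to $L(t_n)$. The monodromy of $L$ in $y$ is a circle diffeomorphism, and its smooth conjugacy class is therefore conserved. Our proof does not classify these conjugacy classes, which is why no small divisors appear.
\end{rmk}

\section{The Cauchy problem on the plane}

In this section we prove Theorem \ref{PlThm}. We take $d=2$, $g=\partial_xv_0$ and
$$
\psi_1=-v_0,\qquad \psi_{k+1}(x,y)=\int_x^\infty r_k(x',y)\,dx' .
$$
All $\psi_k$ vanish for $x\geq D$, and they are bounded with all their derivatives on every half-plane $x\geq-\ell$. For $k\geq3$ they may grow as $x\to-\infty$, so $g$ need not be admissible. However, $\psi_1$ and $\psi_2$ are bounded with all their derivatives on $\bbR^2$, because $r_1$ is supported in the strip $|x|\leq D$. Hence Proposition \ref{AprProp} applies.

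\subsection{The position of the discs}

\begin{lem}\label{PosLem}
For every $T$ there is $C_T$ such that every disc with label $x-\la y-\la^2t$, where $(x,y)\in\bbR^2$ and $0\leq t\leq T$, satisfies
$$
\big|X-x-t|\la|^2\big|+|Y-y-2ta|\leq C_T\qquad\hbox{on }\bbC .
$$
\end{lem}

\begin{proof}
All translates of $\psi_1$ and $\psi_2$ satisfy the same bounds, so we may assume $x=y=0$. Proposition \ref{AprProp} then gives the result for $|\la|\leq8$. It also gives (\ref{Gest}) and a polynomial bound for $\nabla G_\lb$. Inequality (\ref{Log}) of the Appendix, with $\rho=|\la|/2$ and $\eps$ a large negative power of $\rho$, yields $|\nabla G|\leq C/|\la|$ for $|\la|\geq4$.

It follows that $|G^1|\leq C/|\la|$ for $|\la|\geq8$. Indeed, if $|b|\geq|\la|/2$ we use $|G|\leq C$, and otherwise we integrate $\Im G_b$ from the real axis. Hence $G^0=\Re G+aG^1$ is bounded. Finally, the components of $\Psi_2(U,\la)$ differ from $(X,Y)$ by $O(1/|\la|)$.
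\end{proof}

\subsection{Existence}

Fix $\ell,T>0$, and let $\cK$ be the convex set of labels with $x\geq-\ell$ and $0\leq t\leq T$. By Lemma \ref{PosLem}, all discs with labels in $\cK$ satisfy $X\geq-\ell'$, where $\ell'=\ell+C_T$.

Choose smooth functions $\kappa(x)$ and $\tilde\kappa(x)$ vanishing near $-\infty$, with $\kappa=1$ for $x\geq-\ell'-2$ and $\tilde\kappa=1$ near the support of $\kappa$. Form the Borel sum $\Psi$ from the functions $\tilde\kappa\psi_k$, and replace $L\Psi$ by $\kappa L\Psi$ in (\ref{Ndef}). The function $\kappa L\Psi$ decays as in (a), so Lemma \ref{SmLem} holds for the modified map $\cN$.

For $P\in\cK$, the proof of Proposition \ref{ZProp} identifies the discs with those solutions of $F=\cN(P,F)$ for which $X\geq-\ell'-1$. These solutions form a closed set $\cZ$, which is proper over $\cK$. Proposition \ref{InvProp} holds at its points without change.

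We check that $\cZ$ is open in the set of all solutions over $\cK$. By Lemma \ref{SpLem}(ii), property (a) and the boundedness of $\psi_1,\psi_2$, one has $X-P^0=O(1/|\la|)$, locally uniformly in $(P,F)$. Since $P^0=x+t|\la|^2\geq-\ell$, the inequality $X\geq-\ell'-1$ holds outside a fixed compact set for all $(P,F)$ near a given point of $\cZ$. On that compact set it holds by continuity, because $X\geq-\ell'$ at the given point.

As in the proof of Theorem \ref{DiscThm}, each $P\in\cK$ is therefore the label of exactly one disc. This disc depends smoothly on $P$ up to the boundary of $\cK$, and Proposition \ref{LaxProp} holds. The discs and the coefficients $u_k$ do not depend on $\ell$ or $T$. We obtain a smooth solution $v=-u_1$ of (\ref{Pav}) on $\bbR^2\times[0,\infty)$ with initial value $v_0$.

If $x\geq D$ and $t\geq0$, the flat disc of Example \ref{FlatEx} lies in the half-plane where $g$ and all $\psi_k$ vanish. It is thus the disc with label $P$. Hence $W=P$ and $v=0$.

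\subsection{Uniqueness}

We construct compact domains of dependence for $v$. The principal symbol of (\ref{Pav}) at $v$ is the Lorentzian form
$$
\sigma(k,k)=k_xk_t+k_y^2+v_xk_xk_y-v_yk_x^2 .
$$
For real $a$, let $\theta_a(x,y)$ be the solution of $L\theta_a=0$ at $\la=a$ with $\theta_a(x,0)=x$. It satisfies $\partial_x\theta_a>0$. Put
$$
\Theta_a(x,y,t)=\theta_a(U(a)),
$$
where $U$ is the disc with label $x-\la y-\la^2t$. The variation of $\Theta_a$ is $\partial_x\theta_a\cdot w(a)$. By (\ref{Om}), (\ref{OmP}) and (\ref{Q12}), the covector $-d\Theta_a$ is a positive multiple of
$$
k_a=-dx+(a+v_x)\,dy+(a^2+av_x-v_y)\,dt .
$$
One has $\sigma(k_a,k_a)=0$, and $k_a/a^2\to dt$ as $a\to\infty$. So all these covectors lie on the same half of the null cone as $dt$.

Let $K=1+\sup|g|$, and consider
$$
\Omega_\ell=\{0\leq t\leq T,\ \ x\leq D+1,\ \ \Theta_K\geq-\ell,\ \ \Theta_{-K}\geq-\ell\}.
$$
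The level curves of $\theta_{\pm K}$ satisfy $\pm\,dx/dy\in[1,2K]$. By Lemma \ref{PosLem}, $U(\pm K)$ stays at a bounded distance from $(x,y)$. Hence $x\geq|y|-\ell-C$ on $\Omega_\ell$, and $\Omega_\ell$ is compact. As $\ell\to\infty$, these sets exhaust $\{0\leq t\leq T,\ x\leq D+1\}$. Their null faces meet transversally, since $dt$, $k_K$ and $k_{-K}$ are independent.

Let $\tilde v$ be another smooth solution as in Theorem \ref{PlThm}. The difference $z=\tilde v-v$ satisfies
$$
z_{xt}+z_{yy}+v_xz_{xy}-v_yz_{xx}=\tilde v_{xx}z_y-\tilde v_{xy}z_x .
$$
For large $N$, the differential of $\tau=Nt-x$ is timelike on $\Omega_\ell$ and lies inside the same half-cone. Consider the energy current
$$
J=e^{-s\tau}\Big(\sigma(dz,d\tau)\,\sigma(dz,\cdot)-\tfrac12\,\sigma(dz,dz)\,\sigma(d\tau,\cdot)\Big).
$$
On $\Omega_\ell$ one has $\operatorname{div}J\leq(C-c_0s)\,e^{-s\tau}|dz|^2$ with $c_0>0$.

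The outward flux of $J$ is non-negative on the faces $t=T$ and $\Theta_{\pm K}=-\ell$. It vanishes on $x=D+1$. It also vanishes on $t=0$, where $dz$ is proportional to the null covector $dt$. For large $s$, the divergence theorem gives $dz=0$ on $\Omega_\ell$. Since $\ell$ is arbitrary and $z=0$ for $x\geq D$, we conclude that $z=0$. Theorem \ref{PlThm} is proved.

\begin{rmk}
Grinevich and Santini \cite{GS} showed that the initial dynamics is singular in the sense that the limits $t\to0+$ and $x\to-\infty$ do not commute. This is compatible with Theorem \ref{PlThm}, where smoothness at $t=0$ is one-sided and local in $x$. In our proof it corresponds to the behaviour of $\psi_k$ as $x\to-\infty$.
\end{rmk}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We collect here the facts about function spaces that were used above.

\subsection*{A gradient inequality}

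If $f$ is of class $C^2$ on the closed ball $B\subset\bbC$ of radius $\rho$ centred at $\la$, and $0<\eps\leq\rho$, then
\begin{equation}\label{Log}
|\nabla f(\la)|\leq C\Big(\rho^{-1}\sup_B|f|+\log\frac{2\rho}{\eps}\,\sup_B|f_\lb|+\eps\sup_B|\nabla f_\lb|\Big).
\end{equation}
Indeed, $f-\cC(\mathbf 1_Bf_\lb)$ is holomorphic inside $B$ and bounded by $\sup|f|+2\rho\sup|f_\lb|$, so Cauchy's estimate applies to it. The $\la$-derivative of $\cC(\mathbf 1_Bf_\lb)$ at the centre is the principal value of $-\pi^{-1}\int_Bf_\lb(\mu)(\mu-\la)^{-2}d^2\mu$. Split this integral at $|\mu-\la|=\eps$, and subtract $f_\lb(\la)$ in the inner part.

\subsection*{Proof of Lemma \ref{SpLem}}

If $f\in C^{k+1,\alpha}_j$ is symmetric, then $b^{-1}\Im f\in C^{k,\alpha}_j$. Near the real axis this follows from $b^{-1}\Im f=\int_0^1\Im f_b(a+isb)\,ds$, and elsewhere it is clear.

(i) Let $f=p+ibq\in\cA_j$, with $p,q$ real, and let $F\in\cB_k$. Then $f\in C^{2,\alpha}_{j-1}$, so $fF$ and $f_\la F$ are symmetric elements of $C^{1,\alpha}_{j+k-1}$. Moreover,
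$$
b^{-1}\Im(fF)_\la=b^{-1}\Im(f_\la F)+p\,b^{-1}\Im F_\la+q\,\Re F_\la\in C^{0,\alpha}_{j+k-1}.
$$
For the second map, $f_\lb\in C^{1,\alpha}_{j-1}$, and $4b^{-1}\Im f_{\la\lb}=\Delta q\in C^{0,\alpha}_j$ by (\ref{Lap}).

(ii) For $F\in\cB_3$, the function $\cC F$ is symmetric and $O(\jl^{-1})$. Schauder estimates for $\partial_\lb$ give $\cC F\in C^{2,\alpha}_1$. Thus $q=b^{-1}\Im\cC F$ belongs to $C^{1,\alpha}_1$, and off the axis it satisfies
$$
\Delta q=4b^{-1}\Im F_\la\in C^{0,\alpha}_3 .
$$
Since $\nabla q$ is bounded and the axis has codimension $3$, this equation holds on $\bbR^4$ in the sense of distributions. Schauder estimates in $\bbR^4$ give $q\in C^{2,\alpha}_1$.

Finally, (\ref{Log}) with $\rho=|\la|/2$ and $\eps=1$ gives $\nabla\cC F=O(\jl^{-2})$. As in the proof of Lemma \ref{PosLem}, this implies $q=O(\jl^{-2})$. \qed

\subsection*{Proof of Lemma \ref{SmLem}}

On a unit ball, composition with a smooth function is a smooth operation on the Banach algebra $C^{2,\alpha}$. Its differential of order $k$ is bounded by a polynomial in the norm of the argument, multiplied by finitely many suprema of derivatives of the function.

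Let $(P,F)$ range over a bounded set, and apply this remark on the unit ball centred at $\la$. By the estimates for $\Phi_\la^{-1}$, the map $U$ and each of its differentials with respect to $(P,F)$ have $C^{2,\alpha}$-norms bounded by a power of $\jl$. By Lemma \ref{SpLem}(i), $Y_\lb$ and each of its differentials are then bounded in some $\cB_{-N}$, where $N$ may depend on the order.

By (a), the functions $(L\Psi)(U,\la)$ and $\Psi_\lb(U,\la)$, and each of their differentials, are bounded in every $\cA_N$. Now apply the Leibniz rule and Lemma \ref{SpLem}(i) to (\ref{Ndef}), noting that $1\in\cB_0$. All the differentials of $\cN$, computed ball by ball, are bounded in $\cB_j$. By Taylor's formula they are its Fr\'echet differentials. \qed

\end{document}
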